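\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Movbar}{\overline{\mathrm{Mov}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\MM}{\mathcal{M}}
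\newcommand{\eb}{\mathbf{e}}
\newcommand{\fb}{\mathbf{f}}

\title{Termination of flips without bigness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimal Model Program, termination of flips, cone conjecture}
\subjclass[2020]{14E30}

\begin{document}

\begin{abstract}
We prove that every Minimal Model Program for a pseudoeffective projective klt pair terminates, provided that the fibre of the Iitaka fibration satisfies the cone conjecture. This applies in every dimension when the fibre is, for instance, a Mori dream space, an abelian variety or a hyperk\"ahler manifold of known type. With no assumption on the fibre, we extend termination with scaling to programs guided by finitely many effective divisors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove in this paper that flips terminate for a large class of klt pairs $(X,\Delta)$ of any dimension and any nonnegative Kodaira dimension. The extremal rays may be chosen arbitrarily, and neither $\Delta$ nor $K_X+\Delta$ has to be big.

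Corti and Lazi\'c deduced from the finite generation of adjoint rings that flips with scaling terminate when $\Delta$ is big \cite[Theorem~6.5]{CL13}, a result first proved in \cite{BCHM}. They also showed that a stronger, conjectural, form of finite generation gives termination with ample scaling for every $\Delta$ \cite[Theorem~6.8]{CL13}. That conjecture now follows from the existence of good minimal models \cite{Ope26,HJL26}. Building on work of Han, Qi and Zhuang \cite{HQZ25}, Hashizume removed the scaling when $\Delta$ or $K_X+\Delta$ is big \cite{Has26}, and Hu and Huang extended this to log canonical pairs with an ample divisor in the boundary \cite{HH26}. Each of these results needs either scaling or bigness. Birkar's theorem \cite{Bir07} for effective pairs needs neither, but it assumes termination for all pairs of lower dimension.

We replace bigness by a condition on the fibre of the Iitaka fibration. It is a weak form of the cone conjecture of Morrison, Kawamata and Totaro \cite{Kaw97,Tot10}, in which no fundamental domain is required.

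\begin{con}\label{con:cone}
Let $(F,\Theta_F)$ be a projective $\Q$-factorial klt pair with $K_F+\Theta_F\sim_\Q0$. Then there is a cone $\Pi\subseteq\Movbar(F)$, spanned by finitely many effective divisors, whose translates under the pseudo-automorphisms of $(F,\Theta_F)$ contain all big classes in $\Movbar(F)$.
\end{con}

By an \emph{Iitaka fibre} we mean any $\Q$-factorial crepant cover of the geometric generic fibre of the Iitaka fibration of a good minimal model; see Section~\ref{sec:notation}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair such that $K_X+\Delta$ is pseudoeffective. If Conjecture~\ref{con:cone} holds for one Iitaka fibre of $(X,\Delta)$, then every $(K_X+\Delta)$-Minimal Model Program terminates.
\end{thm}

In particular, the cone conjecture implies the termination of flips for all pseudoeffective projective $\Q$-factorial klt pairs. Its known cases give the following.

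\begin{cor}\label{cor:cases}
Every Minimal Model Program for a pseudoeffective projective $\Q$-factorial klt pair terminates if the pair has an Iitaka fibre which is
\begin{enumerate}
\item a Mori dream space, or of Picard number one;
\item an abelian variety;
\item a hyperk\"ahler manifold of one of the known deformation types;
\item of dimension at most two; or
\item rationally connected.
\end{enumerate}
\end{cor}

For example, every sequence of flips terminates on a smooth projective variety birational to a smooth hypersurface of degree $n+2$ in $\mathbb P^{n+1}$, or to a Hilbert scheme of points on a K3 surface. What we actually prove is Theorem~\ref{thm:general}, which also covers some pairs that are not pseudoeffective. Termination with big boundary is the case of that theorem in which the fibre is a point.

Without any assumption on the fibre, we can replace the scaling divisor by finitely many effective divisors. No condition is imposed on their singularities or on the way their coefficients vary.

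\begin{thm}\label{thm:several}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair such that $K_X+\Delta$ is pseudoeffective, and let $D_1,\dots,D_r$ be effective divisors on $X$. In any $(K_X+\Delta)$-Minimal Model Program $X=X_1\dashrightarrow X_2\dashrightarrow\cdots$, there are only finitely many $i$ for which some divisor
\[
\lambda(K_X+\Delta)+x_1D_1+\dots+x_rD_r,\qquad\lambda\in\Q,\quad x_j\in\Q_+,
\]
has big and semiample transform on $X_i$.
\end{thm}

Termination with big scaling for such pairs is the case $r=1$. The theorem implies that every program terminates if the effective cone of $X$ is finitely generated; see Corollary~\ref{cor:finite}.

The main new tool is Lemma~\ref{lem:wronski}. It says that a rational function of degree $m$ on the fibres of a fibration can be replaced by a function on the base, at the cost of changing its valuations by $O(m)$ times their log discrepancy. The functions on the base of the Iitaka fibration have uniformly mild poles on all varieties in the program. The lemma lets us enlarge this field of functions step by step until it is the whole function field. All the estimates are invariant under pseudo-automorphisms of the fibre, and they bound the Cartier indices along the program.

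We do not prove the termination conjecture in full. For pseudoeffective pairs, what remains is Conjecture~\ref{con:cone}, which is open for Calabi--Yau threefolds. For other pairs our method needs the condition $(*)$ of Section~\ref{sec:several}, which does not always hold.

We owe several ideas to earlier work. Bounding Cartier indices along the program through local volumes is the method of \cite{HQZ25}. The passage from bounded indices to termination is Shokurov's \cite{Sho04}; it has become available through Landi's proof of the semicontinuity of minimal log discrepancies \cite{Lan26}. Theorem~\ref{thm:several} uses Hashizume's finiteness criterion. Our Wronskians are those of Diophantine approximation, and the translations in Lemma~\ref{lem:cover} follow \cite{Kaw97,Li23}. Three of the results we rely on are recent preprints; they are stated as Theorems~\ref{thm:gmm}--\ref{thm:has}. Case (5) of Corollary~\ref{cor:cases} also uses the preprint \cite{RC26}.

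\section{Notation and conventions}\label{sec:notation}

We work over $\C$ unless another ground field is named, and we use the terminology of \cite{KM98,BCHM}. Boundaries are effective $\Q$-divisors. A \emph{fibration} is a projective surjective morphism of normal varieties with connected fibres. We write $\Movbar(F)$ for the closure of the movable cone of $F$. A \emph{pseudo-automorphism} of a pair is a birational self-map which is an isomorphism in codimension one and preserves the boundary.

Let $\LL$ be a function field of transcendence degree $n$ over $\C$. A \emph{model} of $\LL$ is a normal quasi-projective variety whose function field is identified with $\LL$. We identify a prime divisor $P$ on a model with its valuation $f\mapsto P(f)$, so that the same $P$ may be a prime divisor of several models. A \emph{geometric valuation} is a positive rational multiple of such a valuation.

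Let $Y$ be a projective model and $v$ a geometric valuation. The number $v(G)$ is defined for every $\R$-Cartier divisor $G$ on $Y$. For an effective Weil $\Q$-divisor $D$ we put
\[
\bar v(D)=\inf\{v(G)\mid G\text{ is $\Q$-Cartier and }G\geq D\text{ near the centre of }v\}.
\]
This function is monotone, homogeneous and subadditive, and it equals $v(D)$ when $D$ is $\Q$-Cartier. If $D\leq G+E$, with $G$ a $\Q$-Cartier divisor and $E\geq0$, then $\bar v(D)\leq v(G)+\bar v(E)$.

We write $a_{Y,\Gamma}(v)$ for the log discrepancy, and $a_Y=a_{Y,0}$. A \emph{log discrepancy function} on $\LL$ is a function $a_{W,\Gamma}$ with positive values, where $W$ is a projective model and $\Gamma$ is a $\Q$-divisor, not necessarily effective. If $\LL'$ is a finite extension of $\LL$, then $v\mapsto a_{W,\Gamma}(v|_\LL)$ is a log discrepancy function on $\LL'$, by the ramification formula \cite[Proposition~5.20]{KM98}.

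If the centre of $v$ on $Y$ is a closed point $y$, let $\mathfrak a_t=\{f\in\OO_{Y,y}\mid v(f)\geq t\}$. Then, by \cite{Cut13},
\[
\vol_Y(v)=\lim_{t\to\infty}\frac{\dim\OO_{Y,y}/\mathfrak a_t}{t^n/n!}=\lim_{t\to\infty}\frac{e(\mathfrak a_t)}{t^n},
\]
where $e$ is the Hilbert--Samuel multiplicity.

We use the following four theorems.

\begin{thm}[{\cite{Ope26}, \cite[Theorem~1.1]{HJL26}}]\label{thm:gmm}
Let $(X,\Theta)$ be a klt pair, projective over a quasi-projective variety $Z$. If $K_X+\Theta$ is pseudoeffective over $Z$, then $(X,\Theta)$ has a good minimal model over $Z$.
\end{thm}

\begin{thm}[{\cite[Theorem~1.1]{Lan26}}]\label{thm:lsc}
For a klt pair $(X,\Delta)$, the function $x\mapsto\mld_x(X,\Delta)$ on the closed points of $X$ is lower semicontinuous.
\end{thm}

\begin{thm}[{\cite[Theorem~1.3]{Has26}}]\label{thm:has}
Let $\YY$ be a set of projective $\Q$-factorial models which are pairwise isomorphic in codimension one, and let $Y_0\in\YY$. Assume that for every effective $\R$-divisor $L$ on $Y_0$ there is $\varepsilon>0$ such that $(Y,\varepsilon D_Y)$ is klt for all $Y\in\YY$ and all $0\leq D\sim_\R L$, where $D_Y$ is the transform of $D$. Then $\YY$ is finite.
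\end{thm}

\begin{thm}[{\cite[Corollary~1.4]{XZ21}}]\label{thm:xz}
Let $y$ be a closed point of a $\Q$-factorial klt variety $Y$ of dimension $n$. Assume that $a_Y(v)^n\vol_Y(v)\geq\delta>0$ for all geometric valuations $v$ with centre $y$. Then every Weil divisor on $Y$ has Cartier index at most $n^n/\delta$ at $y$.
\end{thm}

In the last statement we used that the local volume is an infimum over geometric valuations \cite{LX20}.

Let $(X,\Theta)$ be a projective klt pair with $K_X+\Theta$ pseudoeffective. Let $(X',\Theta')$ be a $\Q$-factorial good minimal model, and let $g\colon X'\to T$ be the fibration defined by $K_{X'}+\Theta'$. An \emph{Iitaka fibre} of $(X,\Theta)$ is a projective $\Q$-factorial klt pair $(F,\Theta_F)$ over $\overline{\C(T)}$, together with a generically finite crepant morphism onto the geometric generic fibre of $(X',\Theta')\to T$. A small $\Q$-factorialisation of that fibre is an example. The field $\overline{\C(T)}$ is isomorphic to $\C$, so results on complex varieties apply to $F$.

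\section{Two estimates for valuations}

In this section and the next we fix $\LL$ and a log discrepancy function $a$ on $\LL$. The first estimate is a well-known form of Izumi's inequality.

\begin{lem}\label{lem:izumi}
Let $G$ be an $\R$-Cartier divisor on a projective model $W$, and let $a'$ be another log discrepancy function. There is a constant $C$ such that, for all geometric valuations $v$:
\begin{enumerate}
\item $v(D)\leq Ca(v)$ for every effective $\R$-Cartier divisor $D\equiv G$;
\item $|v(G)|\leq Ca(v)$, and $|v(f)|\leq Cm\,a(v)$ for all $m\geq1$ and all nonzero $f\in H^0(W,mG)$;
\item $a'(v)\leq Ca(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Passing to a higher model, we may assume that $a=a_{W,\Gamma}$ and $a'=a_{W,\Gamma'}$, with $(W,\Gamma)$ log smooth. The coefficients of $\Gamma$ are at most $1-\varepsilon$ for some $0<\varepsilon<1$, so $a\geq\varepsilon a_W$. If $A$ is very ample, the multiplicity of $D$ at any point is at most $G\cdot A^{n-1}$. Hence $v(D)\leq(G\cdot A^{n-1})a_W(v)$ by \cite[Proposition~9.5.13]{Laz04}, which gives (1). For (2), write $G$ as a difference of effective divisors, and apply (1) to these and to $\frac1m\ddiv f+G$. Finally, $a'(v)-a(v)=v(\Gamma-\Gamma')$, so (3) follows from (2).
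\end{proof}

The second estimate is a relative version of the first. Its point is that the constant depends on the degree of a function along the fibres only.

\begin{lem}\label{lem:wronski}
Let $k\supseteq\C$ be a subfield of $\LL$ which is algebraically closed in $\LL$, and let $U$ be a model of $\LL$. Let $V\subset\LL$ be a finite dimensional $k$-subspace which contains $1$ and generates the field $\LL$ over $k$. Denote by $V^m$ the span of the products of $m$ elements of $V$.

There are a constant $C$ and a finite set $\Sigma$ of prime divisors of $U$, all nontrivial on $k$, with the following property. For every $m\geq1$, every nonzero $s\in V^m$ and every geometric valuation $v$, there are $c\in k^*$ and $N\geq1$ such that:
\begin{enumerate}
\item $\frac1Nv(c)\leq v(s)+Cm\,a(v)$;
\item $\frac1Nu(c)\geq u(s)-Cm\,a(u)$ for every geometric valuation $u$;
\item $\frac1NP(c)\geq P(s)$ for every prime divisor $P\notin\Sigma$ of $U$ which is nontrivial on $k$.
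\end{enumerate}
\end{lem}

\begin{proof}
If $k=\LL$, take $c=s$. Assume that $\LL$ has transcendence degree $d\geq1$ over $k$. Below, $C$ stands for various constants independent of $m$, $s$, $u$ and $v$.

Let $z_0=1,z_1,\dots,z_l$ be a basis of $V$, and let $Z\subseteq\mathbb P^l_k$ be the variety with homogeneous coordinate ring $\bigoplus V^m$. It is geometrically integral, with function field $\LL$. Fix a Gr\"obner basis of its ideal. The standard monomials of degrees $m$ and $2m$ give bases $\eb=(e_1,\dots,e_N)$ of $V^m$ and $\eb'=(e_1',\dots,e'_{N'})$ of $V^{2m}$. The Hilbert function of $Z$ is eventually a polynomial, so $N'\leq CN$.

\smallskip\noindent\emph{Step 1: derivations.}
Choose a transcendence basis $y_1,\dots,y_n$ of $\LL$ over $\C$ with $y_{d+1},\dots,y_n\in k$. The derivations $\partial_i=\partial/\partial y_i$, for $i\leq d$, are $k$-linear. We claim that
\begin{equation}\label{eq:der}
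u(\partial_if)\geq u(f)-Ca(u)\quad\text{for all }f\in\LL^*.
\end{equation}
We may take $i=1$, and $u$ a prime divisor on a smooth model. Put $\eta=d\log y_1\wedge\dots\wedge d\log y_n$. Then
\[
\frac{y_1\partial_1f}{f}\,\eta=d\log f\wedge d\log y_2\wedge\dots\wedge d\log y_n,
\]
and the right-hand side has at most a simple pole along $u$. Fix a smooth projective model $W$. By Lemma~\ref{lem:izumi} we have $|u(y_1)|\leq Ca(u)$ and
\[
1+\mult_u\eta=a_W(u)+u(\ddiv_W\eta)\leq Ca(u).
\]
This proves \eqref{eq:der}.

\smallskip\noindent\emph{Step 2: Wronskians.}
For $\fb=(f_1,\dots,f_p)\in\LL^p$ and a tuple $\alpha=(\alpha_1,\dots,\alpha_p)$ of multi-indices in $\Z_{\geq0}^d$, let $\Wr_\alpha(\fb)=\det(\partial^{\alpha_i}f_j)$. Call $\alpha$ \emph{small} if $|\alpha_i|\leq2m\deg Z$ for all $i$. We need three facts.
\begin{enumerate}
\item[(a)] If $\alpha$ is small, then $u(\Wr_\alpha(\fb))\geq\sum_ju(f_j)-Cmp\,a(u)$.
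\item[(b)] If $\alpha$ is small, the $f_j$ are monomials of degree at most $2m$ in the $z_i$, and $\Wr_\alpha(\fb)\neq0$, then $|u(\Wr_\alpha(\fb))|\leq Cmp\,a(u)$.
\item[(c)] If $f_1,\dots,f_p\in V^{2m}$ are linearly independent over $k$, then $\Wr_\alpha(\fb)\neq0$ for some small $\alpha$.
\end{enumerate}
Fact (a) follows from \eqref{eq:der}. For (b), choose an effective divisor $G$ on $W$ so large that $z_i\in H^0(W,G)$ for all $i$, and that each $\partial_i$ maps $H^0(W,jG)$ into $H^0(W,(j+1)G)$ for all $j\geq0$. Then $\Wr_\alpha(\fb)\in H^0(W,CmpG)$, and Lemma~\ref{lem:izumi}(2) applies.

For (c), take a general closed point $x$ of $Z_{\bar k}$, so that the $y_i-y_i(x)$ with $i\leq d$ are local parameters at $x$. By B\'ezout's theorem, a nonzero element of $V^{2m}\otimes_k\bar k$ vanishes at $x$ to order at most $2m\deg Z$. So the matrix $(\partial^\beta f_j(x))$, where $|\beta|\leq2m\deg Z$, has rank $p$.

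\smallskip\noindent\emph{Step 3: proof of (1) and (2).}
Let $M$ be the $N'\times N$ matrix over $k$ with $s\eb=\eb'M$. For a subset $I\subseteq\{1,\dots,N'\}$ with $N$ elements, let $c_I$ be the corresponding maximal minor of $M$.

By (c), there is a small $\alpha$ with $\Wr_\alpha(\eb)\neq0$; choose one for which $\sum|\alpha_i|$ is minimal. When we expand $\Wr_\alpha(s\eb)$ by the Leibniz rule, the terms involving a derivative of $s$ vanish by minimality. Together with the Cauchy--Binet formula, this gives
\[
s^N\Wr_\alpha(\eb)=\Wr_\alpha(s\eb)=\sum_Ic_I\Wr_\alpha(\eb'_I).
\]
On some nonzero term of the sum, $v$ is at most its value on the left-hand side. By (b), the corresponding minor $c=c_I$ satisfies (1).

Now choose a small $\beta$ with $\Wr_\beta(\eb')\neq0$, and let $J$ be the complement of $I$. Since the derivations are $k$-linear,
\[
\Wr_\beta(s\eb,\eb'_J)=\pm c\,\Wr_\beta(\eb').
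\]
All $u(e_j)$ and $u(e_j')$ are at least $-Cm\,a(u)$. Hence (a) and (b) give $u(c)\geq Nu(s)-CmN'a(u)$. As $N'\leq CN$, this is (2).

\smallskip\noindent\emph{Step 4: proof of (3).}
Let $A\subset k$ be a smooth finitely generated $\C$-algebra with field of fractions $k$, and let $S=A[tz_0,\dots,tz_l]\subset\LL[t]$. After localising $A$, we may assume that our Gr\"obner basis is monic with coefficients in $A$, so that the standard monomials form an $A$-basis of $S$. We may also assume that the fibres of $\Spec S\to\Spec A$ are integral \cite[9.7.7]{EGA}. Then $S/\mathfrak pS$ is a domain, in which $t\neq0$, for every prime ideal $\mathfrak p$ of $A$. None of this depends on $m$.

The variety $\Spec A[z_1,\dots,z_l]$ is birational to $U$ and flat over $A$. Therefore, with finitely many exceptions, each prime divisor $P$ of $U$ which is nontrivial on $k$ is given by an ideal $\mathfrak pA[z_1,\dots,z_l]$ with $\mathfrak p$ of height one. Let $\Sigma$ be the set of exceptions. For $P\notin\Sigma$ as above, a uniformiser of $A_{\mathfrak p}$ is a uniformiser for $P$, and the residues of $e_1,\dots,e_N$ are linearly independent over the residue field of $\mathfrak p$. So if $s=\sum\gamma_je_j$ with $\gamma_j\in k$, then $P(s)=\min P(\gamma_j)$. The entries of $M$ are $A$-linear combinations of the $\gamma_j$, and (3) follows.
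\end{proof}

\section{Controlled models}

A \emph{weighted model} is a projective model $Y$ of $\LL$ together with a positive function $b$ on the geometric valuations. The basic example is a $\Q$-factorial klt variety $Y$ with $b=a_Y$. We need the extra generality in order to pass to finite covers.

For a model $U$, we denote by $\partial_UY$ the sum of the prime divisors of $Y$ which are not prime divisors of $U$.

\begin{dfn}\label{dfn:control}
A set $\YY$ of weighted models is \emph{controlled by $U$} if there is a constant $C$ such that
\[
a(v)\leq Cb(v),\qquad\bar v(\partial_UY)\leq Cb(v),\qquad a(P)\leq C
\]
for all $(Y,b)\in\YY$, all geometric valuations $v$ and all prime divisors $P$ of $Y$. It is \emph{totally controlled} if it is controlled by every model.
\end{dfn}

By Lemma~\ref{lem:izumi}(3), this does not depend on the choice of $a$.

Let $k_U\subseteq\LL$ be the field of fractions of $\OO(U)$. It is algebraically closed in $\LL$, because $\OO(U)$ is integrally closed in $\LL$. A prime divisor of $U$ is \emph{horizontal} if it is trivial on $k_U$, and \emph{vertical} otherwise.

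\begin{lem}\label{lem:vertical}
Let $\YY$ be controlled by $U$. If $P$ is a vertical prime divisor of $U$, then $\YY$ is controlled by $U\setminus P$. If $k_U=\LL$, then $\YY$ is totally controlled.
\end{lem}

\begin{proof}
There is a nonzero $f\in\OO(U)$ with $P(f)>0$. By Lemma~\ref{lem:izumi} and the third inequality in Definition~\ref{dfn:control}, the poles of $f$ on all $Y\in\YY$ have order at most some constant $C_1$. Hence
\[
\partial_{U\setminus P}Y\leq\ddiv_Yf+(C_1+1)\partial_UY.
\]
Since $v(f)\leq C_2a(v)$ for a constant $C_2$, the first claim follows. If $k_U=\LL$, every prime divisor of $U$ is vertical. Given another model, we can then remove from $U$ the finitely many prime divisors which are not prime divisors of that model.
\end{proof}

The next lemma is the argument of \cite{HQZ25} in our setting.

\begin{lem}\label{lem:volume}
If $\YY$ is totally controlled, there is $\delta>0$ such that $b(v)^n\vol_Y(v)\geq\delta$ for all $(Y,b)\in\YY$ and all geometric valuations $v$ whose centre on $Y$ is a closed point.
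\end{lem}

\begin{proof}
Take an affine model $U$ and algebraically independent functions $y_1,\dots,y_n\in\OO(U)$. Let $y\in Y$ be the centre of $v$. Choose a $\Q$-Cartier divisor $G$ such that $G\geq\partial_UY$ near $y$ and $v(G)\leq2Cb(v)$, with $C$ as in Definition~\ref{dfn:control}.

Let $f$ be a nonzero polynomial of degree at most $m$ in the $y_i$. By Lemma~\ref{lem:izumi}, $|u(f)|\leq C_1m\,a(u)$ for all geometric valuations $u$. So $\ddiv_Yf+C_2mG\geq0$ near $y$, for some integer $C_2$. For $m$ sufficiently divisible, let $h$ be a local equation of $C_2mG$. Then $fh\in\OO_{Y,y}$ and $v(fh)<C_3m\,b(v)$. The constants $C_i$ do not depend on $Y$, $v$, $m$ or $f$. It follows that $\dim\OO_{Y,y}/\mathfrak a_t\geq\binom{m+n}{n}$ for $t=C_3m\,b(v)$, and we can take $\delta=C_3^{-n}$.
\end{proof}

\begin{dfn}
A model $U$ is \emph{tame} if there is a normal projective variety over $k_U$, with function field $\LL$, all of whose prime divisors are prime divisors of $U$.

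Let $D_1,\dots,D_r$ be effective integral divisors on $U$. A projective model $Y$ is \emph{directed by $D_1,\dots,D_r$} if there are a big semiample $\Q$-divisor $H$ on $Y$ and numbers $x_j\in\Q_+$ such that
\[
P(H)=\sum_jx_j\mult_PD_j
\]
for every horizontal prime divisor $P$ of $U$.
\end{dfn}

Nothing is required of $H$ along the other prime divisors. The following proposition is the heart of the paper.

\begin{pro}\label{pro:key}
Let $\YY$ be controlled by $U$, and assume that every member of $\YY$ is directed by $D_1,\dots,D_r$. Assume that $U\setminus\bigcup_{j\in J}\Supp D_j$ is tame for every subset $J\subseteq\{1,\dots,r\}$, including the empty set. Then $\YY$ is totally controlled.
\end{pro}

\begin{proof}
We argue by induction on $r$. By Lemma~\ref{lem:vertical} we may assume that $k=k_U$ is not $\LL$. Let $Z$ be a normal projective $k$-variety as in the definition of tameness of $U$. Its prime divisors are horizontal.

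For each $(Y,b)\in\YY$, fix $H$ and $x_j$ as in the definition. After scaling, $H$ is Cartier and basepoint free, and the $x_j$ are integers. Let $m=\max x_j$, with $m=0$ if $r=0$. If $m=0$, then the sections of all multiples of $H$ have no poles on $Z$, and so they lie in $k$. This is impossible, as $H$ is big. Thus $m\geq1$, and in particular $\YY$ is empty when $r=0$.

Choose an effective very ample divisor $A$ on $Z$ with $\mult_PA\geq\sum_j\mult_PD_j$ for all prime divisors $P$ of $Z$. Replacing it by a multiple, we may assume that $V=H^0(Z,A)$ satisfies $V^p=H^0(Z,pA)$ for all $p\geq1$. Then $H^0(Y,H)\subseteq V^m$.

Let $C$ and $\Sigma$ be given by Lemma~\ref{lem:wronski}. Let $U_1$ be obtained from $U$ by removing the divisors in $\Sigma$ and the vertical components of the $D_j$. By Lemma~\ref{lem:vertical}, $\YY$ is controlled by $U_1$. Put
\[
D_{j,Y}=\sum_P(\mult_PD_j)P,
\]
where $P$ runs over the prime divisors common to $Y$ and $U_1$.

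Fix a geometric valuation $v$. As $H$ is basepoint free, there is $s\in H^0(Y,H)$ with $v(s)=-v(H)$. Let $c$ and $N$ be given by Lemma~\ref{lem:wronski} for $s$ and $v$. We claim that
\begin{equation}\label{eq:key}
\sum_jx_jD_{j,Y}\leq H+\tfrac1N\ddiv_Yc+C_1m\,\partial_{U_1}Y,
\end{equation}
where $C_1$ does not depend on $Y$ or $v$. Let $P$ be a prime divisor of $Y$, and note that $P(H)+P(s)\geq0$. There are three cases.
\begin{itemize}
\item If $P$ is a divisor of $U_1$ and is trivial on $k$, then $P(c)=0$, and both sides have the same coefficient.
\item If $P$ is a divisor of $U_1$ and is nontrivial on $k$, the coefficient on the left is zero. The one on the right is nonnegative by Lemma~\ref{lem:wronski}(3).
\item If $P$ is a component of $\partial_{U_1}Y$, the coefficient on the left is zero. By Lemma~\ref{lem:wronski}(2) we have $P(H)+\frac1NP(c)\geq-Cm\,a(P)$, and $a(P)$ is bounded.
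\end{itemize}
This proves \eqref{eq:key}.

By Lemma~\ref{lem:wronski}(1), $v(H)+\frac1Nv(c)\leq Cm\,a(v)$. Hence \eqref{eq:key} gives
\[
\bar v\Big(\sum_jx_jD_{j,Y}\Big)\leq Cm\,a(v)+C_1m\,\bar v(\partial_{U_1}Y)\leq C_2m\,b(v),
\]
with $C_2$ independent of $Y$ and $v$.

Let $\YY_j\subseteq\YY$ be the subset on which $x_j=m$. On $\YY_j$ we obtain $\bar v(D_{j,Y})\leq C_2b(v)$ for all $v$. Put $U^j=U\setminus\Supp D_j$. Since $\partial_{U^j}Y\leq\partial_{U_1}Y+D_{j,Y}$, the set $\YY_j$ is controlled by $U^j$. A horizontal prime divisor of $U^j$ is also horizontal on $U$, so the members of $\YY_j$ are directed by the restrictions to $U^j$ of the $D_i$ with $i\neq j$. By induction each $\YY_j$ is totally controlled, and hence so is $\YY=\bigcup\YY_j$.
\end{proof}

Tameness will come from the existence of good minimal models.

\begin{lem}\label{lem:tame}
Let $U\to T$ be a fibration onto an affine variety, and let $(U,\Theta)$ be a klt pair with $K_U+\Theta\sim_\Q0$. If $D$ is an effective $\Q$-Cartier divisor on $U$, then $U\setminus\Supp D$ is tame.
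\end{lem}

\begin{proof}
For small rational $\varepsilon>0$, the pair $(U,\Theta+\varepsilon D)$ has a good minimal model $U\dashrightarrow U_1$ over $T$. So there is a fibration $h\colon U_1\to S$ over $T$ such that the transform of $D$ is $h^*D_S$, with $D_S$ effective and ample. For sufficiently divisible $m$ we have $H^0(U,mD)=H^0(S,mD_S)$. Therefore the field of fractions of $\OO(U\setminus\Supp D)$ is $\C(S)$. The prime divisors of the generic fibre of $h$ are prime divisors of $U$, and none of them is a component of $D$.
\end{proof}

\section{Termination with several scaling divisors}\label{sec:several}

For the rest of the paper we work in the following situation.

\begin{itemize}
\item[$(*)$] $X$ is a projective $\Q$-factorial variety, the pairs $(X,\Delta)$ and $(X,\Theta)$ are klt, $K_X+\Theta$ is pseudoeffective, and $\lambda K_X+\mu\Delta-\Theta$ is $\Q$-linearly equivalent to an effective divisor for some $\lambda,\mu\in\Q$.
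\end{itemize}

The main example is $\Theta=\Delta$, when $K_X+\Delta$ is pseudoeffective. If some combination of $K_X$ and $\Delta$ is big, we can take for $\Theta$ a general ample $\Q$-divisor such that $K_X+\Theta$ is ample. If $(X,\Theta)$ is klt with $K_X+\Theta\sim_\Q0$, then $(*)$ holds for every klt boundary $\Delta$.

Let $\LL=\C(X)$. Let $(X',\Theta')$ be a $\Q$-factorial good minimal model of $(X,\Theta)$, and let $g\colon X'\to T$ be the fibration defined by $K_{X'}+\Theta'$.

We denote by $\MM$ the set of projective $\Q$-factorial models $Y$ such that $X\dashrightarrow Y$ is a birational contraction and $a_{Y,\Delta_Y}\geq a_{X,\Delta}$. Here a subscript $Y$ denotes the transform on $Y$. We weight $Y$ by $b=a_Y$. Every variety in a $(K_X+\Delta)$-Minimal Model Program belongs to $\MM$. The varieties in one program are distinct as models, since each step increases some log discrepancy \cite[Lemma~3.38]{KM98}.

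\begin{lem}\label{lem:start}
For every nonempty open subset $T^\circ\subseteq T$, the set $\MM$ is controlled by $U=g^{-1}(T^\circ)$.
\end{lem}

\begin{proof}
We may take $a=a_{X,\Delta}$. For $Y\in\MM$ we have $a\leq a_{Y,\Delta_Y}\leq a_Y$, which gives the first and third inequalities in Definition~\ref{dfn:control}.

The divisor $K_{X'}+\Theta'$ is $\Q$-linearly equivalent to the pullback of an ample divisor on $T$, and we can choose the latter to be effective and to contain $T\setminus T^\circ$. This yields an effective divisor $B\sim_\Q K_X+\Theta$ whose support contains $\partial_UX$, because the divisors contracted by $X\dashrightarrow X'$ lie in the stable base locus of $K_X+\Theta$. By $(*)$, there are $\lambda',\mu'\in\Q$ and a divisor $B'\geq\partial_UX$ with $B'\sim_\Q\lambda'K_X+\mu'\Delta$.

Now $\partial_UY\leq B'_Y$, and
\[
v(B'_Y)=v(B')+\lambda'\big(a_X(v)-a_Y(v)\big)+\mu'\big(v(\Delta_Y)-v(\Delta)\big).
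\]
We have $0\leq v(\Delta_Y)\leq a_Y(v)$, as $(Y,\Delta_Y)$ is klt. By Lemma~\ref{lem:izumi}, the numbers $v(B')$, $a_X(v)$ and $v(\Delta)$ are bounded by a fixed multiple of $a(v)$, hence of $a_Y(v)$. This gives the second inequality.
\end{proof}

Choose $T^\circ$ affine and such that $K_{X'}+\Theta'\sim_\Q0$ on $U=g^{-1}(T^\circ)$. Then $k_U=\C(T)$, and the horizontal prime divisors of $U$ are the prime divisors of the generic fibre of $g$.

\begin{thm}\label{thm:finite}
Let $D_1,\dots,D_r$ be effective divisors on $U$. Let $\YY\subseteq\MM$ be a set of models which are pairwise isomorphic in codimension one and directed by $D_1,\dots,D_r$. Then $\YY$ is finite.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:start} and~\ref{lem:tame} and Proposition~\ref{pro:key}, the set $\YY$ is totally controlled. Fix $Y_0\in\YY$ and an effective $\R$-divisor $L$ on $Y_0$. Control by $Y_0\setminus\Supp L$ gives $v(L_Y)\leq Ca_Y(v)$ for all $Y\in\YY$. If $0\leq D\sim_\R L$, then by Lemma~\ref{lem:izumi}(1),
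\[
v(D_Y)=v(L_Y)+v(D)-v(L)\leq v(L_Y)+v(D)\leq C'a_Y(v),
\]
where $C'$ does not depend on $Y$, $D$ or $v$. Now apply Theorem~\ref{thm:has}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:several}]
Take $\Theta=\Delta$, and let $B\sim_\Q K_X+\Delta$ be as in the proof of Lemma~\ref{lem:start}. No component of $B$ is a horizontal prime divisor of $U$, and every divisor contracted by the program is a component of $B$. Hence the horizontal prime divisors of $U$ are prime divisors of all the $X_i$.

If the transform of $\lambda(K_X+\Delta)+\sum x_jD_j$ on $X_i$ is big and semiample, then so is that of $\lambda B+\sum x_jD_j$. Thus $X_i$ is directed by the transforms of $D_1,\dots,D_r$ on $U$. All but finitely many of the $X_i$ are isomorphic to one another in codimension one, so Theorem~\ref{thm:finite} applies.
\end{proof}

\begin{cor}\label{cor:finite}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair with $K_X+\Delta$ pseudoeffective, and take $\Theta=\Delta$. Assume that finitely many effective divisors span either
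\begin{enumerate}
\item the effective cone of $X$, up to numerical equivalence; or
\item the effective cone of the generic fibre of $g$, up to $\Q$-linear equivalence.
\end{enumerate}
Then only finitely many models occur in all $(K_X+\Delta)$-Minimal Model Programs together. In particular, all these programs terminate.
\end{cor}

\begin{proof}
Let $Y$ occur in such a program. In case (1), some nonnegative rational combination of the given divisors has ample transform on $Y$. In case (2), the restriction to the generic fibre of the transform of an ample divisor on $Y$ is $\Q$-linearly equivalent to such a combination. As in the previous proof, $Y$ is in both cases directed by the divisors on $U$ which the given ones induce. The divisors contracted by $X\dashrightarrow Y$ are among the components of $B$, so we conclude by applying Theorem~\ref{thm:finite} finitely many times.
\end{proof}

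\section{Conjecture \ref{con:cone} implies termination}

In general, infinitely many models of $\MM$ are isomorphic in codimension one: this happens whenever $(X,\Delta)$ has infinitely many minimal models. So instead of proving finiteness, we bound Cartier indices. That this suffices is due to Shokurov \cite{Sho04}, and we recall his argument.

\begin{lem}\label{lem:shokurov}
Let $(X_i,\Delta_i)$ be a sequence of flips of projective klt pairs. If there is an integer $q>0$ such that all $q(K_{X_i}+\Delta_i)$ are Cartier, then the sequence is finite.
\end{lem}

\begin{proof}
Suppose that it is infinite, and let $n$ be the dimension. Let $E_i\subset X_i$ be the flipping locus and $E_i^+\subset X_{i+1}$ the flipped locus. Let $\alpha_i$ be the smallest log discrepancy of a prime divisor over $X_i$ with centre in $E_i$. Theorem~\ref{thm:lsc} implies that all minimal log discrepancies at closed points are at most $n$, so $\alpha_i\in\frac1q\Z\cap(0,n]$. After truncating the sequence, there are $\alpha$ and $d$ such that $\alpha_i\geq\alpha$ for all $i$, and such that for infinitely many $i$ some divisor of log discrepancy $\alpha$ has a $d$-dimensional centre contained in $E_i$.

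By Theorem~\ref{thm:lsc}, the set
\[
W_i=\{x\in X_i\mid\mld_x(X_i,\Delta_i)\leq\alpha+d\}
\]
is closed. By \cite[Proposition~2.3]{Amb99}, a subvariety $S$ lies in $W_i$ if and only if the minimal log discrepancy at its generic point is at most $\alpha+d-\dim S$. Divisors with centre in $E_i^+$ have log discrepancy greater than $\alpha$ on $X_{i+1}$. Hence every component of $W_{i+1}\cap E_i^+$ has dimension less than $d$. On the other hand, $W_i\cap E_i$ contains a $d$-dimensional subvariety for infinitely many $i$.

For a closed or locally closed set $W$, let $\rho(W)$ be the dimension of the span of the classes of $d$-dimensional subvarieties in the Borel--Moore homology group $H_{2d}^{BM}(W,\Q)$. Since $W_i\setminus E_i\simeq W_{i+1}\setminus E_i^+$, restriction to this open set gives
\[
\rho(W_i)\geq\rho(W_i\setminus E_i)=\rho(W_{i+1}).
\]
The inequality is strict if $W_i\cap E_i$ contains a $d$-dimensional subvariety, because its class in the projective set $W_i$ is nonzero. This happens infinitely often, which is a contradiction.
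\end{proof}

We return to the situation $(*)$. Let $(F,\Theta_F)$ be an Iitaka fibre of $(X,\Theta)$ with $\dim F>0$. The group $\mathcal A=\Aut^0(F,\Theta_F)$ is an abelian variety of the same dimension as $\Pic^0(F)$; see \cite{Amb05} and \cite[Theorem~4.5]{Xu20}. We first convert Conjecture~\ref{con:cone} into a statement about linear equivalence over a fixed function field.

\begin{lem}\label{lem:cover}
Assume Conjecture~\ref{con:cone} for $(F,\Theta_F)$. Then the pair and its morphism to the geometric generic fibre of $g$ descend to a variety $F'$ over a finite extension $k'$ of $\C(T)$, on which there are
\begin{enumerate}
\item a group $\mathcal G$ of pseudo-automorphisms of the pair over $k'$, generated by $\mathcal A(k')$ and finitely many elements $\varphi_1,\dots,\varphi_p$, and
\item effective Cartier divisors $D_1,\dots,D_r$,
\end{enumerate}
with the following property. For every big divisor $H$ on $F'$ whose linear system has no fixed components, there are $\varphi\in\mathcal G$ and $x_j\in\Q_+$ such that $\varphi^*H\sim_\Q\sum x_jD_j$.
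\end{lem}

\begin{proof}
Let $E_1,\dots,E_l$ be effective Cartier divisors which span $\Pi$. The translates of $\Pi$ cover the interior of $\Movbar(F)$. By \cite[Corollary~4.15]{Loo14}, the image of the group of pseudo-automorphisms of $(F,\Theta_F)$ in $\mathrm{GL}(N^1(F)_\R)$ is therefore finitely generated. Let $\varphi_1,\dots,\varphi_p$ be lifts of generators. Choose $k'$ so that the $\varphi_i$ and the $E_j$, as well as the pair and the morphism, are defined over it.

For $\xi\in\mathcal A$, write $\tau_\xi$ for the corresponding automorphism. A Cartier divisor $E$ on $F'$ defines a homomorphism
\[
\psi_E\colon\mathcal A\to\Pic^0(F'),\qquad\xi\mapsto\tau_\xi^*E-E.
\]
It is additive in $E$ and, up to torsion, depends only on the numerical class of $E$. If $E$ is big, the kernel is proper and acts faithfully on the projective space $|mE|$ for suitable $m$, so it is finite. Hence, for every big $\Q$-divisor $E$, we get a bijection
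\[
\psi_E\colon\mathcal A(k')\otimes\Q\to\Pic^0(F')(k')\otimes\Q.
\]

By the Lang--N\'eron theorem \cite{Con06}, the group $\mathcal A(k')$ is generated by a divisible subgroup and finitely many points $\xi_1,\dots,\xi_h$. For $I\subseteq\{1,\dots,h\}$, put $\xi_I=\sum_{i\in I}\xi_i$. Let $D_1,\dots,D_r$ be the divisors $\tau_{\xi_I}^*E_j$, for all $I$ and $j$.

Given $H$, there is a word $\varphi$ in the $\varphi_i^{\pm1}$ such that $\varphi^*H\equiv E$, where $E$ is a nonnegative rational combination of the $E_j$. Since $E$ is big, we can write
\[
\varphi^*H\sim_\Q E+\psi_E\Big(\xi+\sum_it_i\xi_i\Big),\qquad\xi\in\mathcal A(k'),\quad t_i\in[0,1]\cap\Q.
\]
Then $\tau_{-\xi}^*\varphi^*H\sim_\Q E+\sum t_i\psi_E(\xi_i)$. This is a rational convex combination of the classes $E+\psi_E(\xi_I)\sim_\Q\tau_{\xi_I}^*E$, and the lemma follows.
\end{proof}

We can now prove the general form of our main result.

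\begin{thm}\label{thm:general}
In the situation $(*)$, assume that Conjecture~\ref{con:cone} holds for an Iitaka fibre of $(X,\Theta)$. Then there is an integer $q>0$ such that $qD$ is Cartier for every Weil divisor $D$ on every $Y\in\MM$. Moreover, every $(K_X+\Delta)$-Minimal Model Program terminates.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:shokurov}, the second claim follows from the first. By Theorem~\ref{thm:xz}, it is enough to find $\delta>0$ such that
\begin{equation}\label{eq:goal}
a_Y(v)^n\vol_Y(v)\geq\delta
\end{equation}
for all $Y\in\MM$ and all geometric valuations $v$ centred at closed points of $Y$.

If the fibre is a point, then $k_U=\LL$, and \eqref{eq:goal} follows from Lemmas~\ref{lem:start}, \ref{lem:vertical} and~\ref{lem:volume}. Otherwise we use the notation of Lemma~\ref{lem:cover}. Let $\LL'=k'(F')$. It is a finite extension of $\LL$, say of degree $e$, and $\mathcal G$ acts on it by $k'$-automorphisms.

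\smallskip\noindent\emph{Step 1: an invariant set of divisors.}
Let $T'$ be the normalisation of $T^\circ$ in $k'$. After shrinking the affine variety $T^\circ$, and $U=g^{-1}(T^\circ)$ with it, we may assume the following.
\begin{itemize}
\item $T'$ is smooth, and $F'$ is the generic fibre of a fibration $U'\to T'$ which has a proper generically finite morphism onto $U$.
\item The boundary on $F'$ extends to a klt boundary $\Theta_{U'}$ with $K_{U'}+\Theta_{U'}\sim_\Q0$, and the $D_j$ extend to effective Cartier divisors on $U'$.
\item Each $\varphi_i$ is an isomorphism in codimension one on $U'$, and $\mathcal A$ extends to an abelian scheme over $T'$ acting on $U'$.
\end{itemize}
A point of $\mathcal A(k')$ extends to a section over $T'$, since $T'$ is smooth. Therefore $\mathcal G$ permutes the prime divisors of $U'$. Note that $k_{U'}=k'$, so the horizontal prime divisors of $U'$ are the prime divisors of $F'$.

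\smallskip\noindent\emph{Step 2: an invariant log discrepancy function.}
On $\LL'$ we use the log discrepancy function $a(v)=a_{X',\Theta'}(v|_\LL)$. We claim that it is $\mathcal G$-invariant.

Choose $m>0$ and a rational $m$-canonical form $\omega$ on $X'$ such that $\ddiv\omega+m\Theta'=g^*A$, with $A$ a Cartier divisor on $T$. If $v$ is a prime divisor on a model of $\LL'$, then
\[
m\,a(v)=m+\mult_v\omega-v(g^*A),
\]
and the last term depends only on $v|_{k'}$. The zeros and poles of $\omega$ on $F'$ are given by $-m$ times the boundary. So for $\varphi\in\mathcal G$, the function $c=\varphi^*\omega/\omega$ has no zeros or poles on $F'$, and it lies in $k'$. Hence
\[
m\,a(v\circ\varphi^*)=m\,a(v)+v(c).
\]
The valuations $v$ and $v\circ\varphi^*$ agree on $k'$. Iterating $\varphi$ and $\varphi^{-1}$, we find that $m\,a(v)+j\,v(c)>0$ for all $j\in\Z$. Thus $v(c)=0$, which proves the claim.

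\smallskip\noindent\emph{Step 3: moving each model into a fixed cone.}
For $Y\in\MM$, let $\pi\colon Y'\to Y$ be the normalisation in $\LL'$, and weight $Y'$ by $b(v)=a_Y(v|_\LL)$. A prime divisor of $Y'$ lying over a prime divisor of $U$ is a prime divisor of $U'$, so $\partial_{U'}Y'\leq\pi^*\partial_UY$. The ramification indices of $\pi$ are at most $e$. Hence, by Lemma~\ref{lem:start}, the set of all $(Y',b)$ is controlled by $U'$.

The group $\mathcal G$ acts on weighted models of $\LL'$, by changing the identification of the function field and transporting the weight. By Steps 1 and 2, this action preserves the three inequalities of Definition~\ref{dfn:control}, with the same constant. So the set of all translates of all $(Y',b)$ is controlled by $U'$.

Let $H$ be a very ample divisor on $Y'$, and put $H_{F'}=\sum P(H)P$, where $P$ runs over the prime divisors of $F'$. The functions in $H^0(Y',H)$ are sections of $H_{F'}$, and they show that $H_{F'}$ is big and that its linear system has no fixed components. By Lemma~\ref{lem:cover}, some translate of $Y'$ is directed by $D_1,\dots,D_r$; here we replace $H$ by a $\Q$-linearly equivalent divisor.

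Choose one such translate for each $Y\in\MM$. By Lemma~\ref{lem:tame} and Proposition~\ref{pro:key}, the chosen translates form a totally controlled set. Lemma~\ref{lem:volume} gives $\delta'>0$ such that
\[
b(v)^n\vol_{Y'}(v)\geq\delta'
\]
on each of them, for all $v$ centred at closed points. This inequality does not involve the identification of the function field, so it holds on every $(Y',b)$.

\smallskip\noindent\emph{Step 4: descent.}
Let $v$ be a geometric valuation of $\LL$ centred at a closed point of $Y$. Extend it to a valuation $v'$ of $\LL'$, with centre $y'\in Y'$. The valuation ideals satisfy $\mathfrak a_t(v)\OO_{Y',y'}\subseteq\mathfrak a_t(v')$. So the multiplicity of $\mathfrak a_t(v')$ is at most $e$ times that of $\mathfrak a_t(v)$, and $\vol_{Y'}(v')\leq e\vol_Y(v)$. As $b(v')=a_Y(v)$, this proves \eqref{eq:goal} with $\delta=\delta'/e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:cases}]
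The theorem is the case $\Theta=\Delta$ of Theorem~\ref{thm:general}. For the corollary we check Conjecture~\ref{con:cone}. In case (1), take $\Pi=\Movbar(F)$. Case (2) is \cite{PS12}. In case (3), a rational polyhedral cone $\Pi$ is given by \cite[Theorem~6.25]{Mar11}. Its generators are big or isotropic, and for the known deformation types the isotropic ones are effective too; see \cite{MO22} and the references there. Case (4) follows from (1) and \cite{Tot10}. Case (5) is the main result of \cite{RC26}, whose hypothesis on good minimal models holds by \cite{Ope26,HJL26}.
\end{proof}

\begin{rem}
The other two examples of $(*)$ give termination for pairs that need not be pseudoeffective. If some combination of $K_X$ and $\Delta$ is big, the fibre is a point, and Theorem~\ref{thm:general} recovers the termination theorems of \cite{CL13,Has26} for big boundaries, in the $\Q$-factorial case with rational coefficients. If $X$ is rationally connected and carries a klt boundary $\Theta$ with $K_X+\Theta\sim_\Q0$, then by \cite{RC26} the theorem shows that every $(K_X+\Delta)$-Minimal Model Program terminates, for every klt boundary $\Delta$ on $X$.
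\end{rem}

\end{document}
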